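# Bourgain's Theorem and FRT Trees in Fully Dynamic Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $\varepsilon>0$, we give a deterministic data structure that maintains an embedding of a weighted graph into Euclidean space, under edge insertions and deletions, with distortion $O_\varepsilon(\log n)$ for all pairs simultaneously. An update, or a query for the image of a vertex, takes $O(n^\varepsilon)$ worst-case time. The same structure gives the optimal order of distortion in every $\ell_p$, and random dominating trees with the optimal expected stretch $O_\varepsilon(\log n)$. At this update time, the previous bounds for both problems were $(\log n)^{\Theta(1/\varepsilon)}$, in expectation only. A reduction from a 3SUM-hard problem indicates that the hidden constant must grow as $\varepsilon\to0$. When edge lengths only increase, we maintain all coordinates explicitly, with distortion $O(\log n)$ and almost-linear total time.

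## 1. Introduction

Every $n$-point metric embeds into $\ell_2$ with distortion $O(\log n)$ [Bou85], and into $\ell_p$ with distortion $O(1+\frac{\log n}{p})$ [Mat97]. It also embeds into a random dominating tree with expected stretch $O(\log n)$ [FRT04]. All three bounds are tight for expanders [LLR95, Mat97, Bar96]. Banihashem, Hajiaghayi, Kowalski, Olkowski and Springer [BHK+24] asked whether low-distortion embeddings can be maintained while a graph changes.

Graphs in this paper are undirected, with $n$ vertices, $m$ edges and integer lengths in $[1,W]$, where $W=\mathrm{poly}(n)$. We write $d$ for the current shortest-path metric.

### Previous results

The best previous bounds known to us are below. Here $q\ge2$ is a constant integer and $Q$ is the number of updates.

| Reference | Updates | Guarantee | Time |
|---|---|---|---|
| [BHK+24] | length increases | $\ell_p$, expected distortion $O(\log^3 n)$ | $m^{1+o(1)}+\tilde O(Q)$ total |
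| [BCH+25] | arbitrary | $\ell_p$, expected distortion $O(\log n)^{3q-1}$ | $m^{1/q+o(1)}$ per update, $O(q\log^2n)$ per query |
| [FGH21] | arbitrary | trees, expected stretch $O(\log n)^{3q-2}$ | $m^{1/q+o(1)}$ amortized per update |

All three algorithms are randomized. Deterministic fully dynamic neighborhood covers of quality $n^{o(1)}$ appear in [CKL+24].

*Expected distortion* controls only $\mathbb E\|\phi(u)-\phi(v)\|_p$ for each pair. This is much weaker than Bourgain's guarantee: the sampled map need not even be injective.

It is shown in [BHK+24] that a true low-distortion embedding may have to move $\Omega(n)$ points per update when updates are arbitrary. A fast fully dynamic algorithm must therefore represent the map implicitly and return $\phi(v)$ on request.

### New results

**Theorem 1 (fully dynamic embeddings).** There is a constant $c>0$ such that the following holds for every $\varepsilon\in[\log^{-c}n,1]$, with $A=2^{\mathrm{poly}(1/\varepsilon)}$. A deterministic data structure, with preprocessing time $O((m+n)n^\varepsilon)$, supports edge insertions, edge deletions and the following queries in $O(n^\varepsilon)$ worst-case time each.

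**(a)** Given $p\in[1,\infty]$ and a vertex $v$, return a sparse vector $\phi_p(v)$. The map $\phi_p$ depends only on the initial graph and the updates so far. For all $u,v$,
$$d(u,v)\le\|\phi_p(u)-\phi_p(v)\|_p\le A\Big(1+\frac{\log n}{p}\Big)d(u,v).$$

**(b)** Using random bits, return $\psi(v)\in\mathbb R^{O(\log n)}$. With high probability, $\psi$ has distortion at most $A\log n$ in $\ell_p$ for every $p\in[1,2]$.

**(c)** Using random bits, return the path from $v$ to the root of a random tree $T$ whose leaves are the vertices. For all $u,v$, we have $d_T(u,v)\ge d(u,v)$ and $\mathbb E\,d_T(u,v)\le A\log n\cdot d(u,v)$.

All queries between two consecutive updates refer to the same $\psi$ and $T$. These are drawn afresh after each update, so (b) and (c) hold against an adaptive adversary.

For fixed $\varepsilon$, these distortions match the static lower bounds up to a constant factor. Letting $\varepsilon\to0$ slowly gives Euclidean distortion $f(n)\log n$ in $n^{o(1)}$ time, for any efficiently computable $f\to\infty$. The next reduction is evidence that the factor $f$ cannot be removed.

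**Theorem 2 (conditional lower bound).** For every $p\in[1,\infty)$ there is $c_p>0$ such that the following holds for every constant $C\ge1$. Suppose a fully dynamic algorithm gives query access to a map with
$$d(u,v)\le\|\phi(u)-\phi(v)\|_p\le C\log n\cdot d(u,v)\quad\text{for all }u,v,$$
with preprocessing time $O((m+n)^{1+c_p/C})$ and amortized update and query time $O(n^{c_p/C})$. It need only be correct with high probability against an oblivious adversary. Then the 3SUM-hard triangle-listing problem of [ABF23], stated in Section 7, can be solved in time $n^{2-\Omega(1)}$.

This obstacle disappears in the original model of [BHK+24].

**Theorem 3 (explicit decremental embedding).** Under $Q$ length increases chosen by an oblivious adversary, one can explicitly maintain a map $V\to\mathbb R^{O(\log^2n)}$ in total time $(m+n)^{1+o(1)}+O(Q)$. With high probability it has distortion $O(\log n)$ in every $\ell_p$ at all times. For $p\in[1,2]$ the dimension can be reduced to $O(\log n)$.

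Theorem 1 has two costs relative to earlier work. Its queries take $n^\varepsilon$ time, whereas those of [BCH+25] take polylogarithmic time. Its tree is implicit, whereas that of [FGH21] is explicit.

### Method

We use the dynamic distance oracle of Haeupler, Long and Saranurak [HLS24] as a black box. Approximate distances are not Lipschitz functions, so they cannot serve directly as coordinates. Moreover, a hierarchy of periodically rebuilt embeddings normally loses logarithmic factors at every level.

We instead maintain a sparse family of Lipschitz bump functions, which we call an *atlas*. After a batch of updates, we build a new atlas on the endpoints of the changed edges only. We glue it to the old atlas by a local Lipschitz extension that loses a constant factor. We also keep the *sum over all scales* of the logarithm of the overlap at $O_\varepsilon(\log n)$. As a result, a factor $\log n$ is lost only once, when the atlas is converted into an embedding.

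## 2. Conventions and atlases

Logarithms are base 2, $x_+=\max(x,0)$, and $\tilde O$ hides polylogarithmic factors. We assume $n$ is large. We work on a word RAM, consider $\mathrm{poly}(n)$ operations, and do not optimize space.

We may assume the graph is always connected. To arrange this, add a vertex joined to all others by edges of length $nW$; no finite distance changes. Fix $L=O(\log n)$ such that all distances are less than $2^L$.

Put $h=\lceil5/\varepsilon\rceil$ and $b=\lceil n^{1/h}\rceil$. If $c$ is small enough, then $b$ exceeds every fixed power of $\log n$, all our quantities of the form $2^{\mathrm{poly}(h)}$ are at most $n$, and $\tilde O(b^4)=O(n^\varepsilon)$.

**Definition.** Let $(X,d)$ be a finite metric space with integer distances. An *atlas* is a family of *charts*. Each chart $C$ has a scale $j\in\{0,\dots,L\}$, a center $c_C\in X$, and a function $w_C:X\to\{0,1,\dots,2^j\}$. We require:

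- **(A1)** For every $v$ and $j$, some chart of scale $j$ has $w_C(v)=2^j$.
- **(A2)** If $C$ has scale $j$ and $w_C(v)>0$, then $d(v,c_C)<2^j$.

Let $s_j(v)\ge1$ be the number of scale-$j$ charts that are positive at $v$. The atlas has *parameters* $(D,s,\Lambda)$, where $D\ge1$, if every $w_C$ is $D$-Lipschitz and, for every $v$,
$$\max_j s_j(v)\le s,\qquad \sum_j\log s_j(v)\le\Lambda .$$
The *label* of $v$ lists the name, scale, center and value $w_C(v)$ of each chart positive at $v$.

The *singleton charts* at scale $j$ are the functions $2^j\mathbf 1_{\{v\}}$, with center $v$, for $v\in X$. They satisfy (A1) and (A2) and are $2^j$-Lipschitz.

**Theorem 4.** One can deterministically maintain an atlas of a fully dynamic graph with parameters
$$D=2^{\mathrm{poly}(h)},\qquad s=\tilde O(b),\qquad\Lambda=O(h^2\log n).$$
Preprocessing takes $\tilde O((m+n)b^3)$ time. In the worst case, an update takes $\tilde O(b^4)$ time and computing a label takes $\tilde O(b^2)$ time.

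Section 3 derives Theorem 1 from Theorem 4. Sections 4–6 prove Theorem 4.

## 3. From an atlas to embeddings

Each object below is computed from the label of $v$, in time nearly linear in the size of the label.

Fix $u\ne v$. Write $d=d(u,v)$ and $x_j=s_j(u)+s_j(v)$. We will use
$$\log(x+y)\le1+\log x+\log y\qquad(x,y\ge1).\tag{1}$$
It gives
$$\sum_j(2+\log x_j)\le\Lambda^*:=3(L+1)+2\Lambda=O(h^2\log n).\tag{2}$$

There is a *separating scale* $j$, with $2^j\ge d/4$, at which no chart is positive at both $u$ and $v$. If $d=1$, take $j=0$. Otherwise take the largest $j$ with $2^{j+1}\le d$. Both cases follow from (A2).

### Proof of Theorem 1(a)

If $p>\log n$, map $v$ to $(w_C(v))_C$. The separating scale and (A1) give distance at least $d/4$. The difference vector has at most $n^2$ nonzero entries, each at most $Dd$ in absolute value. Its norm is therefore at most $4Dd$.

Now let $p\le\log n$. Put $B=2^{\lceil p\rceil}$ and $I=\lfloor\log_Bn\rfloor+1$, so that
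$$\frac{\log n}{2p}\le I\le1+\frac{\log n}p .$$
Let $\theta_{j,i}(v)$ be the $B^i$-th largest value $w_C(v)$ among scale-$j$ charts, padding with zeros. Then $\theta_{j,0}=2^j$, and $\theta_{j,I}=0$ because $s\le n<B^I$. Order statistics are 1-Lipschitz in the maximum norm, so each $\theta_{j,i}$ is $D$-Lipschitz.

For a chart $C$ of scale $j$ and $0\le i<I$, define
$$\phi(v)_{C,i}=B^{-i/p}\big(w_C(v)-\theta_{j,i+1}(v)\big)_+ .$$
Call the coordinates with a given pair $(j,i)$ a *block*.

*Upper bound.* Block $(j,i)$ of $\phi(u)-\phi(v)$ has at most $\min(2B^{i+1},x_j)$ nonzero entries. Each has absolute value at most $2Dd\,B^{-i/p}$. Moreover,
$$\sum_{i\ge0}\min(2B,\,x_jB^{-i})\le2B(1+\log_Bx_j)+2\le2B(2+\log x_j).$$
By (2) and $(2B)^{1/p}\le8$,
$$\|\phi(u)-\phi(v)\|_p\le16D(\Lambda^*)^{1/p}d.$$

*Lower bound.* At the separating scale $j$, the vectors $\phi(u)$ and $\phi(v)$ have disjoint supports. Let $g_i=\theta_{j,i}(u)-\theta_{j,i+1}(u)$. If $g_i>0$, block $(j,i)$ of $\phi(u)$ has at least $B^i$ entries of size at least $B^{-i/p}g_i$. Its norm is thus at least $g_i$. Since $\sum_ig_i=2^j$, Hölder's inequality gives
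$$\|\phi(u)-\phi(v)\|_p\ge I^{1/p-1}d/4.$$

The distortion is at most $64DI(\Lambda^*/I)^{1/p}$. Since $\Lambda^*/I=O(h^2p)$ and $p^{1/p}\le2$, this is $O(Dh^2I)$. Rescaling proves (a). Rounding the scalar factors to powers of two costs only a constant factor. ∎

### Proof of Theorem 1(b)

Let $M$ have $k=O(\log n)$ rows of independent random signs, and put $\psi=M\phi_2$. Draw each column when it is first needed, and store it until the next update.

For a fixed vector $x$, with probability $1-e^{-\Omega(k)}$ the following holds for all $p\in[1,2]$:
$$\Omega(\|x\|_2)\le k^{-1}\|Mx\|_1\le k^{-1/p}\|Mx\|_p\le k^{-1/2}\|Mx\|_2\le2\|x\|_2.\tag{3}$$
For the first inequality, Paley–Zygmund shows that each row has $|(Mx)_i|\ge\|x\|_2/2$ with probability at least $3/16$, and we apply a Chernoff bound. The middle two are power-mean inequalities. The last is the Johnson–Lindenstrauss bound for sign matrices [Ach03]. A union bound over all pairs proves (b). ∎

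### Proof of Theorem 1(c)

We apply the rounding of [CKR05, FRT04] to charts. Order the charts uniformly at random, and independently draw each $\vartheta_j$ uniformly from $\{0,\dots,2^j-1\}$. The order is generated lazily, as charts are first seen.

Let $C_j(v)$ be the first scale-$j$ chart with $w_C(v)>\vartheta_j$. It exists by (A1). The level-$j$ ancestor of $v$ in $T$ is the sequence $(C_L(v),\dots,C_j(v))$, and the edge above it has length $2^{j+1}$. The root is the empty sequence. By (A2) at scale 0, distinct vertices get distinct leaves.

Let $j$ be the largest scale with $C_j(u)\ne C_j(v)$. Then $2^{j+2}\le d_T(u,v)<2^{j+3}$. Also $d<2^{j+2}$, either by (A2) at scale $j+1$ or because $j=L$. So $T$ dominates $d$.

Now fix any scale $j$. List the scale-$j$ charts positive at $u$ or $v$ in decreasing order of $\max(w_C(u),w_C(v))$. Suppose $C_j(u)\ne C_j(v)$. Then the first chart in the random order that exceeds $\vartheta_j$ at $u$ or $v$ does so at exactly one of them. For this to be the $i$-th listed chart, two independent events must occur:

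- $\vartheta_j$ separates its two values, which has probability at most $Dd/2^j$;
- it precedes the first $i-1$ listed charts, which has probability $1/i$.

Hence, by (2),
$$\mathbb E\,d_T(u,v)\le\sum_j2^{j+3}\cdot\frac{Dd}{2^j}(1+\ln x_j)\le8D\Lambda^*d.\qquad∎$$

## 4. An atlas on a set of terminals

This section builds an atlas on a set $U\subseteq V$ in time $\tilde O(|U|b^3)$, however small $U$ is.

**Theorem A ([HLS24], main theorem).** For some constant $c_0>0$ and every $\delta\in[\log^{-c_0}n,1]$, there is a deterministic $2^{\mathrm{poly}(1/\delta)}$-approximate distance oracle for fully dynamic undirected graphs with polynomially bounded positive integer lengths. Initialization on a graph of size $m_0$ takes $O(m_0^{1+\delta})$ time. Updates take $O(n^\delta)$ worst-case time, and queries take $O(\delta^{-4}\log\log n)$ time.

Run this oracle with $\delta=1/h$ on the graph together with an isolated *source* vertex. Make it fully persistent [DSST89] by storing its memory in a binary trie with path copying, at a cost of $O(\log n)$ per memory access. Any version can then be queried, or updated to create a new version. Its time bounds still hold because they are worst-case. We discard any memory changes made by queries.

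Fix a time, with metric $d$, and a nonempty set $Y\subseteq V$. In $\tilde O(|Y|b)$ time we can create a version in which the source is joined to $Y$ by unit edges. For $v\notin Y$, the distance to the source is $d(v,Y)+1\le2d(v,Y)$. Answering 0 for $v\in Y$, we obtain in $\tilde O(1)$ time an integer $e(v,Y)$ with
$$d(v,Y)\le e(v,Y)\le\alpha\,d(v,Y).$$
Here $\alpha=2^{\mathrm{poly}(h)}\ge2$ is a power of two. Write $e(v,z)=e(v,\{z\})$ and put $\beta=\alpha^h$.

**Lemma 5 (near neighbors).** A nonempty set $X\subseteq V$ can be preprocessed in $\tilde O(|X|b)$ time to answer the following query in $\tilde O(kb)$ time. Given $v\in V$ and $k\ge1$, return a set $N_k(v)\subseteq X$ of size $\min(k,|X|)$, and the values $e(v,z)$ for $z\in N_k(v)$, such that
$$e(v,z)\le\beta\,d(v,y)\qquad\text{for all }z\in N_k(v),\ y\in X\setminus N_k(v).$$

*Proof.* Arrange $X$ as the leaves of a tree of depth $h$, with at most $b$ children per node. Identify a node with the set $Y$ of leaves below it, and store an oracle version for each node. To answer a query, descend from the root. At each depth, keep the $k$ children of the previously kept nodes with smallest $e(v,\cdot)$, or all of them if there are fewer than $k$.

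Suppose $y$ is not returned. At some depth $i\ge1$ its ancestor was discarded, so $k$ kept nodes at that depth have estimate at most $\alpha d(v,y)$. A node with estimate at most $\lambda$ has a child at true distance at most $\lambda$, and hence with estimate at most $\alpha\lambda$. So the largest kept estimate grows by a factor of at most $\alpha$ at each further depth. At the leaves it is at most $\alpha^hd(v,y)$. ∎

The next lemma uses a hitting-set hierarchy in the style of [TZ05, RTZ05].

**Lemma 6 (emulator).** Let $\gamma=(8\beta)^{2h+1}$. For nonempty $U\subseteq V$, one can compute in $\tilde O(|U|b^2)$ time a simple weighted graph $H$ on $U$, with $O(|U|b)$ edges, such that $d\le d_H\le\gamma d$ on $U$.

*Proof.* Start with $X_0=U$. Given $X_i$, apply Lemma 5 to it. Join each $x\in X_i$ to each other $z\in N_b(x)$ by an edge of length $e(x,z)$, keeping the shortest of any parallel edges. Clearly $d_H\ge d$.

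Stop if $|X_i|\le b$. Otherwise let $X_{i+1}\subseteq X_i$ be a greedy hitting set for the $b$-element sets $N_b(x)$. Its size is at most $1+|X_i|(\ln n)/b\le|X_i|/\sqrt b$. So we stop at some $i\le2h$, and the size and time bounds follow.

Let $\gamma_i\ge1$ bound the stretch of $H$ on $X_i$. For the last set we can take $\gamma_i=\alpha$. For an earlier set, let $x,y\in X_i$. If $y\in N_b(x)$ or $x\in N_b(y)$, their stretch is at most $\alpha$.

Otherwise choose $x'\in N_b(x)\cap X_{i+1}$ and $y'\in N_b(y)\cap X_{i+1}$. By Lemma 5, both $d_H(x,x')$ and $d_H(y,y')$ are at most $\beta d(x,y)$. Hence $d(x',y')\le(2\beta+1)d(x,y)$. We can therefore take $\gamma_i=2\beta+(2\beta+1)\gamma_{i+1}\le8\beta\gamma_{i+1}$. ∎

The following is the classical sparse cover construction [AP90, ABCP98]. We prove it in the form we need. Put $\omega=1+b\ln n$, and write $B_H(a,R)$ for a closed ball in $H$.

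**Lemma 7 (cover).** For an integer $R\ge1$, one can partition $U$ in $\tilde O(|U|b^3)$ time into *kernels* $K$ with the following properties. Each *cluster* $K^+=\{u:d_H(u,K)\le2R\}$ has $d_H$-diameter at most $28hR$, and each vertex lies in at most $\omega$ clusters.

*Proof.* Let $\mathrm{vol}(S)=\sum_{u\in S}(1+\deg_Hu)\le n^2$. We work in phases. A phase starts with $H'=H$, and with $Y$ the set of vertices not yet in a kernel. While $Y\neq\emptyset$, pick $z\in Y$ and let $B_i$ be the ball of radius $4Ri$ about $z$ in $H'$. Find the least $i\ge0$ with
$$|B_{i+1}\cap Y|\le b\,|B_i\cap Y|\quad\text{and}\quad\mathrm{vol}(B_{i+1})\le b\,\mathrm{vol}(B_i).$$
The first condition fails at most $h$ times and the second at most $2h$ times, so $i\le3h$. Make $K=B_i\cap Y$ a kernel and remove $B_{i+1}$ from $Y$. Delete from $H'$ its ball of radius $4Ri+2R$ about $z$.

Throughout the phase, every $y\in Y$ has $B_H(y,2R)\subseteq V(H')$. Indeed, if this ball meets the ball being deleted, then $y\in B_{i+1}$, and $y$ leaves $Y$. It follows that $K^+$ lies in the deleted ball. So the clusters of one phase are disjoint and have radius at most $14hR$.

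Each phase puts at least a $1/b$ fraction of the remaining vertices into kernels, so there are at most $\omega$ phases. A step costs $\tilde O(b\,\mathrm{vol}(B_i))$ by Dijkstra's algorithm, and it deletes $B_i$. A phase therefore costs $\tilde O(|U|b^2)$. ∎

Using these covers directly would give only $\Lambda=O(L\log\omega)$, which is too large by a logarithmic factor. We merge clusters so that the overlap is also bounded by local volume growth. That quantity telescopes over the scales, as in [FRT04, KLMN05].

Let $\mu$ be the least power of two above $84h$. Put $D_0=\mu\gamma$ and $\Lambda_0=\log\mu\cdot\log n$.

**Lemma 8 (terminal atlas).** In $\tilde O(|U|b^3)$ time one can compute all labels of an atlas of $(U,d)$ whose charts are $D_0$-Lipschitz and which has the following property. For $a\in U$, let $t_j(a)$ count the scale-$j$ charts that are positive at some point within distance $2^j/D_0$ of $a$. Then
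$$t_j(a)\le\omega,\qquad\sum_j\log t_j(a)\le\Lambda_0 .$$

*Proof.* If $2^j<\mu$, use singleton charts; then $t_j(a)=1$. Otherwise apply Lemma 7 with $R=2^j/\mu$.

Scan the clusters in decreasing order of size. *Select* each one that is disjoint from all previously selected clusters. For a cluster $P$, let $P^*$ be a largest cluster meeting $P$. Let $\pi(P)$ be a selected cluster that meets $P^*$ and is at least as large as $P^*$; the greedy rule guarantees that one exists. This takes time nearly linear in the total size of the clusters. Passing through $P^*$ shows that every point of $P$ is within $d_H$-distance $84hR<2^j$ of every point of $\pi(P)$.

For each cluster $S$ in the image of $\pi$, create a chart centered at any point of $S$, with function
$$w_S(u)=\mu\max_{K:\ \pi(K^+)=S}\big(R-d_H(u,K)\big)_+ .$$
The values are computed by one truncated Dijkstra search from each kernel. Property (A1) holds because the kernels cover $U$. Property (A2) follows from the previous paragraph and $d\le d_H$. The function is $\mu$-Lipschitz for $d_H$, hence $D_0$-Lipschitz for $d$.

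Suppose $w_S$ is positive within $d$-distance $2^j/D_0$ of $a$, and so within $d_H$-distance $R$. Then $a$ lies in some cluster $P$ with $\pi(P)=S$. This gives $t_j(a)\le\omega$ and $S\subseteq B_H(a,2^j)$.

The cluster of the kernel containing $a$ meets $P$ and contains $B_H(a,R)$. Hence $|S|\ge|P^*|\ge|B_H(a,R)|$. Since selected clusters are disjoint,
$$t_j(a)\le\frac{|B_H(a,2^j)|}{|B_H(a,2^j/\mu)|}.$$
The logarithms of these ratios telescope, and their sum is at most $\log\mu\cdot\log n$. ∎

By the *terminal structure* of $U$ we mean this atlas together with the structure of Lemma 5 for $X=U$.

## 5. Patching an atlas

Define the following powers of two:
$$\kappa=32\beta^2,\qquad\Gamma=32\kappa D_0,\qquad2^\sigma=4\beta\Gamma .$$

**Lemma 9 (patching).** Let $G$ and $G'$ be connected graphs on $V$, with metrics $d$ and $d'$. Suppose they differ only in edges with both ends in a nonempty set $U$, and that we have the terminal structure of $U$ in $G'$.

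Then every atlas of $(V,d)$ with parameters $(D,s,\Lambda)$ determines an atlas of $(V,d')$ with parameters
$$\big(2^\sigma D,\ \ s+\omega,\ \ \Lambda+\Lambda_0+L+1\big).$$
The new label of a vertex can be computed from its old label in $\tilde O(sb)$ time.

*Proof.* A shortest path to $U$ uses no changed edge, so $r(v):=d(v,U)=d'(v,U)$. Lemma 5 with $k=1$ gives, for any $v\in V$, a terminal $a(v)\in U$ and a number $\hat r(v)$ with
$$r(v)\le d'(v,a(v))\le\hat r(v)\le\beta r(v).$$

**Step 1: old charts far from $U$ remain valid.** Call an old chart $C$ of scale $j$ *safe* if $\hat r(c_C)\ge2\beta\,2^j$. This implies $r(c_C)\ge2^{j+1}$. A path of length less than $2^j$ from $c_C$ then avoids $U$, so
$$C\text{ safe and }w_C(v)>0\quad\Longrightarrow\quad r(v)>2^j\ \text{ and }\ d'(v,c_C)<2^j.\tag{4}$$
In particular, a safe $w_C$ vanishes at both ends of every changed edge. It is therefore $D$-Lipschitz along every edge of $G'$, and so $D$-Lipschitz for $d'$.

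In the other direction, $w_C(v)>0$ implies $\hat r(c_C)\ge r(v)-2^j$. Thus
$$w_C(v)>0\text{ and }r(v)\ge4\beta\,2^j\quad\Longrightarrow\quad C\text{ is safe}.\tag{5}$$

Let $\rho(v)$ be the maximum of $w_C(v)$ over safe charts of all scales, or 0 if there are none. It is $D$-Lipschitz for $d'$, and
$$\rho(v)\le r(v)\le8\beta(\rho(v)+1).\tag{6}$$
The left inequality follows from (4). The right one is trivial if $r(v)<4\beta$. Otherwise take the largest $j$ with $4\beta2^j\le r(v)$. Then (A1) and (5) give $\rho(v)\ge2^j>r(v)/(8\beta)$.

Give each safe chart the *anchor* $a_C=a(c_C)$. Let $\mathcal I(v)$ consist of the safe charts positive at $v$, together with one dummy chart private to $v$. The dummy has function identically 0 and anchor $a(v)$. Then $\rho(v)=\max_{C\in\mathcal I(v)}w_C(v)$.

Call the points $a_C$, for $C\in\mathcal I(v)$, the *anchors of $v$*. For a safe $C\in\mathcal I(v)$ of scale $j$, (4) gives
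$$d'(v,a_C)\le2^j+\beta(r(v)+2^j)\le3\beta r(v).$$
The dummy's anchor also lies within $3\beta r(v)$ of $v$. By (6),
$$d'(v,a_C)\le\kappa(\rho(v)+1)\qquad\text{for all }C\in\mathcal I(v).\tag{7}$$

**Step 2: a local Lipschitz extension.** Let $f:U\to\mathbb R$ be $D_0$-Lipschitz for $d'$. Define
$$\bar f(v)=\max_{C\in\mathcal I(v)}\Big[f(a_C)-2\kappa D_0\big(\rho(v)-w_C(v)\big)\Big].$$
This is a Whitney-type extension (compare [LN05]), with a maximum, as in McShane's formula, in place of an average. Using a maximum makes the Lipschitz constant independent of the overlap.

The subtracted penalties are nonnegative, and at least one of them is zero. Hence
$$\min_{C\in\mathcal I(v)}f(a_C)\le\bar f(v)\le\max_{C\in\mathcal I(v)}f(a_C).\tag{8}$$

*Claim: $\bar f$ is $6\kappa D_0D$-Lipschitz for $d'$.*

Let $u\ne v$ and $\delta=d'(u,v)\ge1$. Let $C$ attain the maximum at $u$. If $C\in\mathcal I(v)$, then $\bar f(u)-\bar f(v)\le4\kappa D_0D\delta$, because $\rho$ and $w_C$ are $D$-Lipschitz.

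Otherwise $w_C(v)=0$, so $w_C(u)\le D\delta$ and
$$\bar f(u)\le f(a_C)-2\kappa D_0\rho(u)+2\kappa D_0D\delta .$$
By (8), $\bar f(v)\ge f(a')$ for some anchor $a'$ of $v$. By (7) and $\rho(v)\le\rho(u)+D\delta$,
$$f(a_C)-f(a')\le D_0\big(2\kappa\rho(u)+\kappa D\delta+2\kappa+\delta\big).$$
The terms in $\rho(u)$ cancel, leaving
$$\bar f(u)-\bar f(v)\le D_0(3\kappa D\delta+2\kappa+\delta)\le6\kappa D_0D\delta .$$
The claim follows by symmetry.

**Step 3: the new atlas.** At scales $k<\sigma$, use singleton charts. For $\sigma\le k\le L$, put $\tau_k=2^k/\Gamma\ge1$ and
$$\chi_k(v)=\min\big(2^k,\ (2^{k+1}-\Gamma\rho(v))_+\big).$$
This cutoff equals $2^k$ when $\rho(v)\le\tau_k$, and vanishes when $\rho(v)\ge2\tau_k$. Scale $k$ has two kinds of charts:

- *Inherited charts:* $2^\sigma w_C$, for each safe old chart $C$ of scale $k-\sigma$.
- *Extended charts:* $\min(4\bar f,\chi_k)$, for each scale-$(k-1)$ chart function $f$ of the terminal atlas.

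Each keeps the center of the chart it came from. All values are integers in $[0,2^k]$. Inherited charts are $2^\sigma D$-Lipschitz. Extended charts are $\Gamma D$-Lipschitz by the claim, and $\Gamma\le2^\sigma$.

If $\rho(v)<2\tau_k$, then by (7) every anchor $a$ of $v$ satisfies
$$d'(v,a)\le3\kappa\tau_k\le\frac{2^{k-3}}{D_0},\qquad\text{and hence}\qquad d'(a(v),a)\le\frac{2^{k-2}}{D_0}.\tag{9}$$

*Property (A1).* Suppose $\rho(v)>\tau_k$. By (6), $r(v)>\tau_k=4\beta2^{k-\sigma}$. By (5), an old chart of scale $k-\sigma$ with full value at $v$ is safe. Its inherited chart has value $2^k$ at $v$.

Suppose instead that $\rho(v)\le\tau_k$. Choose a terminal chart $f$ of scale $k-1$ with $f(a(v))=2^{k-1}$. By (9), $f\ge2^{k-2}$ on all anchors of $v$. By (8), $4\bar f(v)\ge2^k=\chi_k(v)$. So the extended chart has value $2^k$ at $v$.

*Property (A2).* For inherited charts this follows from (4). Suppose the chart extended from $f$ is positive at $v$. Then $\rho(v)<2\tau_k$, and by (8), $f$ is positive at some anchor of $v$. By (9), the distance from $v$ to the center is less than $2^{k-3}+2^{k-1}<2^k$.

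*Overlap.* The same argument shows that such an $f$ is positive within distance $2^{k-1}/D_0$ of $a(v)$. The new overlap $s'_k$ therefore satisfies
$$s'_k(v)\le s_{k-\sigma}(v)+t_{k-1}(a(v))\qquad(k\ge\sigma),$$
and $s'_k(v)=1$ for $k<\sigma$. Lemma 8 and (1) now give the stated parameters.

**Step 4: computing a label.** The old label has $\tilde O(s)$ entries. One near-neighbor query for $v$, and one for each listed center, determine $\mathcal I(v)$, the anchors and $\rho(v)$. This takes $\tilde O(sb)$ time and yields the inherited charts.

For each $k$ with $\rho(v)<2\tau_k$, read the scale-$(k-1)$ terminal labels of the anchors. By (9) they contain at most $\omega$ distinct charts $f$. Each value $\bar f(v)$ takes $\tilde O(s)$ time to compute. ∎

An inherited chart keeps its name. An extended or singleton chart is named by the patch that created it, its scale at creation and an index. Names therefore have $O(\log n)$ bits and are consistent across queries.

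## 6. Proof of Theorem 4

We use a standard multilevel schedule of background rebuilding. Let $G_t$ be the graph after $t$ updates. Each update is passed to the oracle, creating a version for $G_t$.

For $0\le i\le h$, let $\ell_i=b^{h-i}$. At every time $T$ divisible by $\ell_i$, start a *level-$i$ job*. It builds the terminal structure in $G_T$ of the following set $U_i(T)$:

- $U_0(T)=V$.
- For $i\ge1$, $U_i(T)$ consists of one fixed vertex and the endpoints of the last $\min(T,2\ell_{i-1})$ updates.

Since $\ell_0\ge n$, we always have $|U_i(T)|=O(b\ell_i)$. By Lemma 8, the job takes $\tilde O(\ell_ib^4)$ time. It depends only on $U_i(T)$ and the oracle version for $G_T$, so later updates do not affect it.

Spread the job evenly over updates $T,\dots,T+\ell_i-1$. Each level then has at most one active job, so the worst-case update time is $\tilde O(b^4)$. The jobs with $T=0$ run during preprocessing, which takes $\tilde O((m+n)b^3)$ time including the oracle.

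At time $t$, define
$$T_h=t,\qquad T_{i-1}=\max\big(0,\ (\lfloor T_i/\ell_{i-1}\rfloor-1)\,\ell_{i-1}\big).$$
The level-$h$ job for time $t$ is finished, since $\ell_h=1$. For $i<h$, either $T_i=0$ or $T_i+\ell_i\le t$. So the level-$i$ job for time $T_i$ is also finished. Moreover $0\le T_i-T_{i-1}<2\ell_{i-1}$. Hence $G_{T_{i-1}}$ and $G_{T_i}$ differ only in edges with both ends in $U_i(T_i)$.

The level-0 job gives an atlas of $G_{T_0}$ with parameters $(D_0,\omega,\Lambda_0)$. Applying Lemma 9 for $i=1,\dots,h$ defines an atlas of $G_t$ with
$$D=2^{\sigma h}D_0=\alpha^{O(h^3)},\qquad s\le(h+1)\omega,\qquad\Lambda\le(h+1)(\Lambda_0+L+1).$$
To compute a label, look up the level-0 label and apply Step 4 of Lemma 9 once for each level. This takes $\tilde O(b^2)$ time. Theorem 4 follows, and with it Theorem 1. ∎

## 7. Proof of Theorem 2

Notation in this section and the next is independent of the preceding sections.

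**Theorem B ([ABF23], hardness of triangle listing).** Fix constants $K\ge3$ and $\delta>0$. Consider $n$-vertex graphs in which all degrees are $\Theta(\sqrt n)$ and there are $O(n^{k/2})$ cycles of length $k$ for each $3\le k\le K$. An $O(n^{2-\delta})$-time algorithm that lists all triangles in such graphs gives a truly subquadratic algorithm for 3SUM.

We solve this problem by placing many distance questions on the edges of one expander. The expander already forces distortion $\Omega(\log n)$. An embedding of distortion $C\log n$ must therefore reveal many of the edge lengths to within a factor $O(C)$.

**The expander.** Let $X$ be a 3-regular expander with $M=\Theta(n^{1/10})$ edges. By Matoušek's Poincaré inequality [Mat97], every map $\phi:V(X)\to\ell_p$ satisfies
$$\operatorname*{avg}_{xy\in E(X)}\|\phi(x)-\phi(y)\|_p^p\ \ge\ \Omega_p(1)\cdot\operatorname*{avg}_{x,y\in V(X)}\|\phi(x)-\phi(y)\|_p^p .$$
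At least half of all pairs in $X$ are at distance $\Omega(\log n)$. So there is a constant $a=a(p)\in(0,1]$ such that, if $\phi$ does not contract the metric $K\,d_X$, then
$$\operatorname*{avg}_{xy\in E(X)}\|\phi(x)-\phi(y)\|_p^p\ge(2aK\log n)^p.\tag{10}$$
Put
$$K=\lceil9C/a\rceil,\qquad\eta=\frac1{4K},\qquad\zeta=\Big(\frac a{2C}\Big)^p,\qquad c_p=\frac a{160}.$$
Since $K\le10C/a$, we have $c_p/C\le\eta/4$.

**Splitting the input.** Let $F$ be a graph as in Theorem B. As in [ABF23], color its vertices independently and uniformly, here with $g=\lceil n^{1/2-\eta}\rceil$ colors. For each set of three colors, form the subgraph induced by those colors, which we call a *piece*. Every triangle lies in some piece.

With high probability, every piece has $O(n^{1/2+\eta})$ vertices and maximum degree $O(n^\eta)$. The disjoint union of the pieces then has size $O(n^{2-\eta})$ and can be built in that time.

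Call an edge of this union an *item*. An item is *short* if it lies on a cycle of length at most $K$ in its piece. The expected number of short items is at most
$$\sum_{k=3}^Kk\cdot O(n^{k/2})\,g^3(3/g)^k=O\big(n^{3/2+\eta(K-3)}\big)=O(n^{7/4}).$$
To *check* an item is to list the triangles through it in its piece. This takes $\tilde O(n^\eta)$ time.

**Testing a batch.** The dynamic graph consists of the union of the pieces, a copy of $X$ with all lengths equal to $K$, and the connecting vertex of Section 2. It has at most $n^2$ vertices, so the embedding expands distances by at most $2C\log n$.

A *batch* consists of $M$ items from distinct pieces, assigned bijectively to the edges of $X$. For each item $st$, assigned to the edge $xy$, delete $st$ and insert unit edges $xs$ and $ty$. Query $\phi$ on $V(X)$, and then undo the updates. *Discard* each item whose edge $xy$ has $\|\phi(x)-\phi(y)\|_p>8C\log n$.

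If an item lies in a triangle of its piece, then $d(x,y)\le4$. Such an item is never discarded.

Suppose the batch contains no short item. Each piece used is attached to $X$ only at its own $x$ and $y$, and every route through it has length more than $K$. So the metric on $V(X)$ is exactly $Kd_X$, and (10) applies. Every edge of $X$ has embedded length at most $2CK\log n$. The fraction $z$ of edges with embedded length above $aK\log n$ therefore satisfies
$$(2a)^p\le a^p+z(2C)^p,$$
which gives $z\ge\zeta$. Since $aK>8C$, at least $\zeta M$ items are discarded.

**The algorithm.** Work in passes. In each pass:

1. Greedily divide the remaining items into batches, until the unassigned items lie in fewer than $M$ pieces. Check and remove the unassigned items.
2. Start a fresh copy of the dynamic algorithm and test every batch. The operations of the pass are fixed in advance, so the adversary is oblivious.
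3. Remove the discarded items. For each batch in which fewer than $\zeta M$ items were discarded, check and remove all of its items.

Each pass removes at least a $\zeta$ fraction of the remaining items, so there are $O(\log n)$ passes. Every item that lies in a triangle is eventually checked.

The dynamic algorithm uses total time $\tilde O\big(n^{(2-\eta)(1+\eta/4)}\big)=\tilde O(n^{2-\eta/2})$. The checks in step 1 cost $\tilde O(Mn^{1/2+3\eta})$. Each batch checked in step 3 contains a short item, which is then removed. These checks therefore have expected total cost $\tilde O(n^{7/4}Mn^\eta)=O(n^{1.9})$.

The expected running time is $n^{2-\Omega(1)}$. Restarting runs that take too long gives the same bound with high probability. ∎

## 8. Proof of Theorem 3

We use Bourgain's original coordinates $d(v,S)$. As noted in [BHK+24], approximations to them need not be Lipschitz. We show how to restore the Lipschitz property cheaply. A static version of this problem is studied in [RHM+23].

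**Theorem C ([BPS21], Theorem I.1.1).** In an undirected weighted graph under edge deletions, and for $\delta>1/\mathrm{polylog}(n)$, one can deterministically and explicitly maintain $(1+\delta)$-approximate distances from a fixed source in total time $m^{1+o(1)}\mathrm{polylog}\,W$.

Since the graph is connected, $m\ge n-1$. Round each length up to a power of two that is at least 2. This changes distances by a factor of at most 2. Only $O(m\log W)$ updates change the rounded graph, and the others cost $O(1)$ each. To simulate increases by deletions, replace each edge by parallel two-edge paths, one for each possible length. From now on, $d$ is the rounded metric.

**Lemma 10.** Let $S\subseteq V$ be nonempty and let $\delta=1/(6\lceil\log n\rceil)$. In total time $m^{1+o(1)}$, one can explicitly maintain a 1-Lipschitz function $f_S$ with
$$(1-2\delta)\,d(v,S)\le f_S(v)\le d(v,S)\qquad\text{for all }v.$$

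*Proof.* Attach a source to $S$ by unit edges and apply Theorem C with accuracy $\delta/2$. Rescaling its estimates and subtracting 1 gives explicit values $\lambda(v)$, set to 0 on $S$, with
$$(1-\delta)d(v,S)\le\lambda(v)\le d(v,S).$$

Start with $f=0$. We only increase $f$, keeping it 1-Lipschitz and zero on $S$. These two properties imply $f\le d(\cdot,S)$, and length increases preserve them. Whenever $f(v)<(1-\delta)\lambda(v)$, we perform the following repair.

Let $J=\lceil\log2m\rceil$. For $0\le i\le J$, put
$$y_i=(1-\delta+i\delta/J)\,\lambda(v),\qquad Z_i=\{u:\ y_i-d(u,v)>f(u)\}.$$
Let $\mathrm{vol}$ denote the sum of degrees. Since $f$ is 1-Lipschitz, every shortest path from $v$ to a vertex of $Z_i$ stays inside $Z_i$. A pruned Dijkstra search therefore finds $Z_i$, with exact distances from $v$, in $\tilde O(\mathrm{vol}\,Z_i)$ time.

The sets $Z_i$ are nested, contain $v$, and have volume at most $2m$. So there is a first $i\ge1$ with $\mathrm{vol}\,Z_i\le2\,\mathrm{vol}\,Z_{i-1}$. Find it and set
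$$f\leftarrow\max\big(f,\ y_i-d(\cdot,v)\big).$$
This changes $f$ only on $Z_i$. The new function is 1-Lipschitz, and it vanishes on $S$ because $y_i\le d(v,S)$. The violation at $v$ is removed and no new violation is created. After initialization, a vertex thus needs to be examined only when its estimate $\lambda$ changes.

The repair costs $\tilde O(\mathrm{vol}\,Z_{i-1})$. Charge $\tilde O(\deg u)$ to each $u\in Z_{i-1}$. The value $f(u)$ was below $\lambda(v)$, and it rises by more than $\delta\lambda(v)/J\ge\delta/(2J)$. So it becomes at least $\delta/(2J)$, and it grows by a factor of at least $1+\delta/J$. Since $f\le\mathrm{poly}(n)$, each vertex is charged $O(J\delta^{-1}\log n)$ times. All repairs together cost $\tilde O(m)$. ∎

Let $N=\lceil\log n\rceil$. For each $i=1,\dots,N$, sample $\Theta(\log n)$ sets $S$, each containing every vertex independently with probability $2^{-i}$. The coordinates are the functions $f_S$, with $f_\emptyset=0$. We check that the argument of [Bou85, LLR95] tolerates the error $\delta$.

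Fix a time and a pair $u\neq v$ at distance $d$. Let $r_i$ be the least radius at which the closed balls about $u$ and $v$ both contain at least $2^i$ vertices, capped at $d/3$. Then $r_0=0$ and $r_N=d/3$.

Suppose $r_i>r_{i-1}$. One of the two open balls of radius $r_i$, say the one about $u$, has fewer than $2^i$ vertices. The closed ball of radius $r_{i-1}$ about $v$ is disjoint from it and has at least $2^{i-1}$ vertices. A set of density $2^{-i}$ misses the first ball and hits the second with probability at least $\frac14(1-e^{-1/2})>\frac1{12}$. In that event,
$$|f_S(u)-f_S(v)|\ge(1-2\delta)r_i-r_{i-1}\ge r_i-r_{i-1}-\delta d.$$

Apply a Chernoff bound, and a union bound over all pairs, all $i$ and the polynomially many rounded graphs. With high probability, this inequality always holds for at least a $1/24$ fraction of the sets of density $2^{-i}$. (It is trivial when $r_i=r_{i-1}$.) The mean absolute coordinate difference is then at least
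$$\frac1{24N}\Big(\frac d3-N\delta d\Big)=\frac d{144N}.$$
The largest coordinate difference is at most $d$. Every normalized $\ell_p$ norm lies between the mean and the maximum, so the distortion is $O(\log n)$ for every $p$.

For $p\in[1,2]$, compose the map with one fixed random sign matrix with $O(\log n)$ rows. The matrix is independent of the maintained maps, so (3) holds for all pairs and all times with high probability. Each coordinate change costs $O(\log n)$ additional time. ∎
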